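# Precise asymptotics for the conformal dimension of Sierpiński carpets

Claude

*Autonomous unpublished manuscript*

**Abstract.** The standard Sierpiński carpet $S_p$ is obtained by repeatedly deleting the middle square of a $p\times p$ grid. Its conformal dimension is not known for any $p$, and the known bounds for the distance of this dimension from $2$ differ by a factor of order $p$. We prove the sharp asymptotic
$$\operatorname{Cdim}S_p=2-\frac{\Gamma(1/4)^4}{8\pi^2}\,\frac1{p^2\log p}+O\Big(\frac1{p^4\log p}\Big).$$
The same law holds for a hole of any shape made of grid squares, with a constant given by a logarithmic capacity. It follows that conformal dimension distinguishes all but finitely many pairs of standard carpets.

The proof builds potentials and stream functions one generation at a time. A tail estimate, uniform in $p$, controls the cells on which they are far from affine.

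## 1. Introduction

**Conformal dimension of carpets.** The conformal dimension $\operatorname{Cdim}X$ of a metric space is the infimum of the Hausdorff dimensions of its quasisymmetric images. Introduced by Pansu [15], it is a basic invariant of self-similar sets and of boundaries of hyperbolic groups. It can rarely be computed. Finding it for the standard carpets $S_p$, with $p\ge3$ odd, is a long-standing problem; see [3, 19].

For $p=3$, Kwapisz [12] obtained the computer-assisted bounds $1.765225\le\operatorname{Cdim}S_3\le1.806703$. Chen, Jiao and Qiu [7] recently showed that no Ahlfors regular image attains this dimension. For general $p$, the known explicit bounds are essentially
$$1+\frac{\log(p-1)}{\log p}\le\operatorname{Cdim}S_p<\frac{\log(p^2-1)}{\log p},\tag{1}$$
due to Tyson [18] and to Keith and Laakso [10]. They place $(2-\operatorname{Cdim}S_p)\log p$ between about $p^{-2}$ and $p^{-1}$. Kigami [11] bounds $\operatorname{Cdim}S_p$ above by the spectral dimension, but that is not known either.

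The bounds (1) separate $S_p$ from $S_{p'}$ only when $p'$ is at least of order $p^2$. Bonk and Merenkov [3] classified the standard carpets up to quasisymmetry using a different invariant.

**Main results.** Put
$$\kappa_0=\frac{\Gamma(1/4)^4}{8\pi^2}=2.1884\ldots$$

**Theorem 1.** *As $p\to\infty$ through odd integers,*
$$\operatorname{Cdim}S_p=2-\frac{\kappa_0}{p^2\log p}+O\Big(\frac1{p^4\log p}\Big).$$

At $p=3$ the first two terms already give $1.7787$, which lies in Kwapisz's interval. For large $p$ the error is smaller than the gap between consecutive carpets.

**Corollary 1.1.** *There is $p_0$ such that $\operatorname{Cdim}S_p<\operatorname{Cdim}S_{p'}$ for all odd $3\le p<p'$ with $p'\ge p_0$. For such pairs, $S_{p'}$ has no quasisymmetric embedding into $S_p$.*

Theorem 1 is a case of a law for holes of arbitrary shape. Let $\square=[-\frac12,\frac12]^2\subset\mathbb C$. Let $K$ be a closed Jordan domain which is a finite union of squares $j+\square$, $j\in\mathbb Z[i]$, and write $|K|$ for its area. For large odd $p$, let $S_p(K)$ be the carpet obtained by deleting the interior of $K/p$ from $\square$ and repeating in every remaining square of side $1/p$. Thus $S_p=S_p(\square)$.

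The complement of a closed Jordan domain of logarithmic capacity $a$ is the image of $\{|\zeta|>a\}$ under a conformal map
$$\psi(\zeta)=\zeta+\beta_0+\beta_1\zeta^{-1}+\beta_2\zeta^{-2}+\cdots.\tag{2}$$
Call the domain *balanced* if $\beta_1=0$. By Lemma 3.1, $AK$ is balanced for some $A\in SL_2(\mathbb R)$.

**Theorem 2.** *If $A\in SL_2(\mathbb R)$ and $AK$ is balanced, then*
$$\operatorname{Cdim}S_p(K)=2-\frac{\kappa}{p^2\log p}+O\Big(\frac1{p^4\log p}\Big),\qquad \kappa=2\pi\operatorname{cap}(AK)^2 .$$

No symmetry of $K$ is assumed, and the theorem shows that $\kappa$ does not depend on the choice of $A$. If $iK=K$, then $\psi(i\zeta)=i\psi(\zeta)$, so $K$ itself is balanced. The unit square has capacity $\Gamma(1/4)^2/(4\pi^{3/2})$ [16], and Theorem 1 follows.

The Hausdorff dimension of $S_p(K)$ obeys the same law with $|K|$ in place of $\kappa$. So it sees only the area of the hole, while the conformal dimension also sees the shape. For example, the $5\times5$ square has $\kappa=25\kappa_0<55$. The cross made of $25$ squares, with four arms of length $6$, contains a segment of length $13$, so it has $\kappa\ge2\pi(13/4)^2>66$. For large $p$ the two carpets have equal Hausdorff dimensions and different conformal dimensions.

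The method also determines the resistance of the standard carpets. The resistance across the $n$th approximation of $S_p$ is comparable to $\rho_p^n$ for some number $\rho_p$ [2, 14]. The spectral dimension is
$$\dim_{\rm sp}S_p=\frac{2\log(p^2-1)}{\log((p^2-1)\rho_p)}.$$

**Theorem 3.** *As $p\to\infty$,*
$$\rho_p=1+\kappa_0p^{-2}+O(p^{-4}),\qquad \dim_{\rm sp}S_p=2-\frac{\kappa_0}{p^2\log p}+O\Big(\frac1{p^4\log p}\Big).$$

Thus Kigami's inequality is an equality up to the error term. Our results are asymptotic. The exact value of $\operatorname{Cdim}S_p$ for a fixed $p$ remains open, and we have not computed $p_0$.

**Heuristic meaning of $\kappa$.** Insulate a balanced hole in a uniform electric field of unit strength. The Dirichlet energy drops by $2\pi$ times the square of the capacity of the hole. In units of the next grid size, there is one new hole per area $p^2$. Each generation should therefore multiply the energy by about $1-\kappa p^{-2}$.

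Lowering the exponent of the energy from $2$ to $2-\epsilon$ multiplies its discrete version by about $p^{\epsilon}$ per generation. The conformal dimension is the exponent at which the two effects cancel, and this gives $\epsilon\log p\approx\kappa p^{-2}$.

**Pressure for a degenerating family.** Multiplicative inequalities for moduli, as in [4, 12], lose a constant factor. Applied to one generation, they give an error of order $1/\log p$, far larger than the quantity sought. Nor are the scales separated: each hole is as large as the spacing of the next holes, and the field is unbounded at its corners.

We attach two numbers to a function on a cell: its energy $E$, and a measure $W$ of its failure to be affine. Up to smaller terms, one generation multiplies $E$ by $1\pm\kappa p^{-2}$, with an error $O(p^{-2}W)$. It also contracts the old $W$ by $O(p^{-1})$ and creates new $W$ of size only $O(p^{-2}E)$. The irregular cells therefore cost $O(p^{-4})$ per generation. This bounds two pressure functions whose zeros enclose the dimension.

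**Related methods.** The closest construction is that of Mackay, Tyson and Wildrick [13]. For carpets with varying ratios $p_k$, they bend curve families around the holes, and show that a Poincaré inequality holds exactly when $\sum p_k^{-2}<\infty$. This points to the order $p^{-2}$, without a sharp constant.

Pairing potentials with flows follows Barlow and Bass [2] and Kwapisz [12]. The heuristic above is the differential effective medium scheme of Bruggeman [5]; see also [1]. The link between polarization and the exterior conformal map is classical [16].

Expanding a dimension through a pressure function goes back to Ruelle [17]. For degenerating families, Dobbs, Graczyk and Mihalache [8] control the error by tail bounds that are uniform in the parameter. Lemma 5.2 has that role here.

**Organization of the paper.** Section 2 recalls how moduli determine the conformal dimension. Section 3 computes the cost of one hole. Sections 4 and 5 construct the test functions and prove the uniform estimates. Section 6 proves Theorem 3, and Section 7 proves Theorem 2 and Corollary 1.1.

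## 2. Carpets and moduli

Fix $K$ and $A$, and fix $R\ge1$ with $K\subset B(0,R)$. Throughout, $p\ge16R$ is odd and large in terms of $K$ and $A$. The constants in $\lesssim$ and $O(\cdot)$, and those called $C$, depend only on $K$ and $A$.

### 2.1 Cells

Let $J=(\mathbb Z[i]\cap p\square)\setminus K$ and $T_j(z)=(z+j)/p$. For a word $\omega=j_1\ldots j_n\in J^n$, put $T_\omega=T_{j_1}\circ\dots\circ T_{j_n}$.

The squares $T_\omega\square$ are the *cells* of generation $n$. We denote their collection by $\mathcal C_n$ and their union by $F_n$, so that $S=S_p(K)=\bigcap F_n$. The sets $T_\omega(K/p)$ are the *holes* of generation $n+1$.

The holes are pairwise disjoint. The boundary of a cell is covered by boundaries of cells of the next generation, so it lies in $S$. By Whyburn's theorem [20], $S$ is a topological carpet, hence connected and locally connected.

### 2.2 The critical exponent

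Fix $t_0\in(0,1)$. A function $\sigma:\mathcal C_n\to[0,\infty)$ is *admissible* if $\sum_{c\cap\gamma\neq\emptyset}\sigma(c)\ge1$ for every curve $\gamma\subset S$ of diameter at least $t_0$. Put
$$M_q(n)=\inf\Big\{\sum_{c\in\mathcal C_n}\sigma(c)^q:\ \sigma\text{ admissible}\Big\}.$$
We may assume $\sigma\le1$, so $M_q(n)$ is non-increasing in $q$.

A compact space is *approximately self-similar* if its balls, rescaled to unit radius, are uniformly bi-Lipschitz to open subsets of the space. We use two results about connected, locally connected spaces of this kind.

- The Ahlfors regular conformal dimension is the infimum of those $q$ for which the combinatorial $q$-modulus of the curves of diameter at least $t_0$ tends to $0$ with the scale, provided $t_0$ is small enough. This is due to Carrasco Piaggio [6] and to Keith and Kleiner. Up to bounded factors, the modulus does not depend on the covers used [4, Proposition 2.2].
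- The Ahlfors regular conformal dimension equals $\operatorname{Cdim}$ (Eriksson-Bique [9, Theorem 1.6]).

The carpet $S$ is approximately self-similar. Indeed, cells form only finitely many patterns in a $3\times3$ block of grid squares, and each pattern that occurs does so at a bounded generation. Hence, for small $t_0$ depending on $S$,
$$\operatorname{Cdim}S=\inf\{q\ge1:\ M_q(n)\to0\text{ as }n\to\infty\}.\tag{3}$$

## 3. The cost of one hole

### 3.1 Balanced position

**Lemma 3.1.** *There is $A\in SL_2(\mathbb R)$ such that $AK$ is balanced.*

*Proof.* For $|\mu|\le1$, let $K_\mu=\{z+\mu\bar z:z\in K\}$. These are non-degenerate continua with connected complements, and they vary continuously in the Hausdorff metric. By the Carathéodory kernel theorem, the ratio $\beta_1/a^2$ of $K_\mu$ is continuous in $\mu$.

If $\mu=e^{2i\theta}$, then $K_\mu$ is a segment of direction $e^{i\theta}$, and $\beta_1/a^2=\mu$. A continuous function on the closed disc which is the identity on the circle has a zero $\mu$ in the open disc. Take $Az=(z+\mu\bar z)/\sqrt{1-|\mu|^2}$. ∎

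For $\xi\in\mathbb R^2$, write $\ell_\xi(z)=\xi\cdot z$ and $\|\xi\|=|(A^{T})^{-1}\xi|$. Let $\langle\cdot,\cdot\rangle$ be the inner product of this norm. Then $\|\nabla(v\circ A)\|=|\nabla v|\circ A$ for every differentiable $v$.

### 3.2 Correctors

Let $\Omega=\mathbb C\setminus K$. Let $\delta(y)$ be the minimum of $1$ and the distance from $y$ to the corners of $K$. Every exterior angle $\vartheta$ of the polygon $AK$ is less than $2\pi$. We may therefore fix $\alpha\in(0,\frac12)$ with $\pi/\vartheta\ge1-\alpha$ for all of them.

**Lemma 3.2.** *For each $\xi$ there are functions $w^\pm=w^\pm_\xi$, continuous on $\overline\Omega$ and smooth in $\Omega$, with the following properties.*

1. *$|w^\pm(y)|\lesssim|\xi|(1+|y|)^{-1}$, and $|D^kw^\pm(y)|\lesssim|\xi|(1+|y|)^{-1-k}\delta(y)^{1-k-\alpha}$ for $k=1,2$.*
2. *$\int_\Omega\|\nabla w^\pm\|^2=(\kappa-|K|)\|\xi\|^2$.*
3. *$\ell_\xi+w^+$ is constant on $\partial K$.*
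4. *$\int_\Omega\langle\xi+\nabla w^-,\nabla v\rangle=0$ for every $v\in W^{1,2}(\Omega)$ with bounded support.*

*Proof.* Since $A$ preserves area, we may change variables by $A$. So assume that $K$ is a balanced polygon and that $\|\cdot\|$ is the Euclidean norm. With $\psi$ as in (2), define
$$w^\pm(\psi(\zeta))=\operatorname{Re}\Big(\mp a^2\xi\zeta^{-1}-\bar\xi\sum_{n\ge2}\beta_n\zeta^{-n}\Big).$$
As $\beta_1=0$,
$$(\ell_\xi+w^\pm)(\psi(\zeta))=\operatorname{Re}\big(\bar\xi\zeta\mp a^2\xi\zeta^{-1}\big)+\operatorname{Re}(\bar\xi\beta_0).\tag{4}$$
With the upper sign, this is constant on $|\zeta|=a$, which gives (3) of the lemma. With the lower sign, it is harmonic with zero normal derivative there. Conformal invariance of the Dirichlet form gives item 4.

The same invariance gives
$$\int_\Omega|\nabla w^\pm|^2=\pi|\xi|^2\Big(a^2+\sum_{n\ge2}n|\beta_n|^2a^{-2n}\Big).$$
The area theorem states that $|K|=\pi\big(a^2-\sum_{n\ge2} n|\beta_n|^2a^{-2n}\big)$. Adding the two identities proves item 2.

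For item 1, note that $w^\pm$ is the real part of a holomorphic function vanishing at infinity. This gives the bounds for large $|y|$. By Schwarz reflection, $\psi^{-1}$ extends analytically across the open sides of $K$. Near a corner $y_0$ of exterior angle $\vartheta$, it is an analytic function of $(y-y_0)^{\pi/\vartheta}$. The remaining bounds follow from (4). ∎

### 3.3 Truncation

Fix a smooth function $\eta$ equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Put
$$\hat w^\pm(y)=\eta(8y/p)\,w^\pm(y).$$
This function equals $w^\pm$ for $|y|\le p/8$ and vanishes for $|y|\ge p/4$. It satisfies item 1 of Lemma 3.2 uniformly in $p$.

From now on, $s$ is an exponent with
$$2\le s\le2+p^{-2}.$$
For large $p$ we have $s\le s_0$, where $s_0\in(2,3]$ is fixed and $s_0\alpha<1$.

**Lemma 3.3.** *For every $\xi$,*
$$\int_\Omega\big(\|\xi+\nabla\hat w^\pm\|^s-\|\xi\|^s\big)-|K|\,\|\xi\|^s\le(\pm\kappa+Cp^{-2})\|\xi\|^s.$$

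*Proof.* By homogeneity, take $\|\xi\|=1$. Drop the sign from the notation, and set
$$x=\|\xi+\nabla\hat w\|^2-1=2\langle\xi,\nabla\hat w\rangle+\|\nabla\hat w\|^2.$$
The gradients of $w$ and $\hat w$ agree for $|y|\le p/8$, and both are $O(|y|^{-2})$ elsewhere. So $\int_\Omega\|\nabla\hat w\|^2$ and $\int_\Omega\langle\nabla w,\nabla\hat w\rangle$ are both $\kappa-|K|+O(p^{-2})$.

For the upper sign, extend $\hat w$ continuously over $K$ by a constant minus $\ell_\xi$. The gradient of the extension has integral zero, so $\int_\Omega\langle\xi,\nabla\hat w\rangle=|K|$. For the lower sign, item 4 gives $\int_\Omega\langle\xi,\nabla\hat w\rangle=-\int_\Omega\langle\nabla w,\nabla\hat w\rangle$. In both cases,
$$\int_\Omega x-|K|=\pm\kappa+O(p^{-2}).$$

Put $\tau=(s-2)/2\le p^{-2}$. Since $x\ge-1$, concavity gives
$$(1+x)^{s/2}\le(1+x)(1+\tau x)=1+x+\tau(x+x^2).$$
Finally, $\int_\Omega x^2\lesssim\int_\Omega(|\nabla\hat w|^2+|\nabla\hat w|^4)\lesssim1$, because $4\alpha<2$. ∎

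## 4. Functions on a cell

Let $d(z)$ be the distance from $z\in\square$ to the four vertices of $\square$. Let $\mathcal U$ be the class of real functions $u$, continuous on $\square$ and $C^2$ in its interior, for which
$$b(u)=\sup_{z\in\operatorname{int}\square}d(z)^{1+\alpha}|D^2u(z)|<\infty.$$
The weight allows for the singularities created by corners of earlier holes. For $u\in\mathcal U$, put
$$\xi=\nabla u(0),\qquad N=|\xi|+b,\qquad E=\int_\square\|\nabla u\|^s,\qquad W=N^{s-1}b.$$
We write $\xi(u)$, $N(u)$, $E(u)$ and $W(u)$ when the function has to be named.

**Lemma 4.1.** *For $u\in\mathcal U$,*
$$|\nabla u(z)-\xi|\lesssim b\,|z|\,d(z)^{-\alpha},\qquad \operatorname{osc}_\square u\lesssim N,\tag{5}$$
$$\big|E-\|\xi\|^s\big|\lesssim W,\qquad N^s\lesssim E+W.\tag{6}$$

*Proof.* For $0\le t\le1$ we have $d(tz)\ge(1-t)/2$ and $d(z)\le d(tz)+1-t$. Hence $d(tz)\gtrsim d(z)+1-t$. Integrating $D^2u$ along $[0,z]$ gives the first bound in (5). It implies $|\nabla u(tz)|\lesssim N(1-t)^{-\alpha}$, and another integration gives the second.

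By (5),
$$\big|\|\nabla u\|^s-\|\xi\|^s\big|\lesssim N^{s-1}b\,d^{-s\alpha},$$
and $d^{-s_0\alpha}$ is integrable. This gives the first bound in (6).

If $|\xi|\le b$, then $N^s\le2W$. Otherwise $N^s\lesssim\|\xi\|^s\lesssim E+W$. ∎

## 5. Refinement and uniform tails

### 5.1 One refinement step

Let $u\in\mathcal U$ and $r=u-u(0)-\ell_\xi$. Choose a sign, and define on $F_1$
$$u^\pm=u+\chi_1+\chi_0,\qquad \chi_1(z)=-\eta(pz/R)\,r(z),\qquad \chi_0(z)=p^{-1}\hat w^\pm_\xi(pz).$$
The term $\chi_1$ makes $u$ affine near the hole $H=K/p$. The term $\chi_0$ is the corrector for that affine function. Both vanish outside $B=B(0,\frac14)$.

Consequently $u^\pm=u$ on $\partial\square$. By item 3 of Lemma 3.2, $u^+$ is constant on $\partial H$.

On $B$ we have $d\gtrsim1$, so $|D^kr|\lesssim b|z|^{2-k}$ for $k=0,1,2$. The derivatives of $\eta(pz/R)$ are supported where $|z|$ is comparable to $1/p$. Therefore
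$$|D^k\chi_1(z)|\lesssim b|z|^{2-k}\quad(k=0,1,2),\qquad \operatorname{supp}\chi_1\subset B(0,2R/p).\tag{7}$$

The *children* of $u$, for the chosen sign, are the functions
$$u_j=p\,u^\pm\circ T_j,\qquad j\in J.$$
They do not depend on $s$.

### 5.2 Energy

**Lemma 5.1.** *For $u\in\mathcal U$,*
$$p^{-2}\sum_{j\in J}E(u_j)\le(1\pm\kappa p^{-2}+Cp^{-4})E+Cp^{-2}W.$$

*Proof.* The left side is $\int_{F_1}\|\nabla u^\pm\|^s$. Write $\Phi=\|\cdot\|^s$, $f=\nabla u$, $\hat f=\nabla(u+\chi_1)$ and $g=\nabla\chi_0$. The left side minus $E$ is $I_0+I_1+I_2$, where
$$\begin{aligned}
I_0&=\int_{B\setminus H}\big(\Phi(\xi+g)-\Phi(\xi)\big)-|H|\,\Phi(\xi),\\
I_1&=\int_{B\setminus H}\big(\Phi(\hat f+g)-\Phi(\hat f)-\Phi(\xi+g)+\Phi(\xi)\big),\\
I_2&=\int_{B\setminus H}\big(\Phi(\hat f)-\Phi(f)\big)+\int_H\big(\Phi(\xi)-\Phi(f)\big).
\end{aligned}$$

Lemma 3.3, rescaled by $1/p$, and (6) give
$$I_0\le(\pm\kappa p^{-2}+Cp^{-4})\|\xi\|^s\le(\pm\kappa p^{-2}+Cp^{-4})E+O(p^{-2}W).$$

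By (5) and (7), $|f-\xi|+|\hat f-\xi|\lesssim b|z|$ on $B$. The integrands of $I_2$ vanish outside $B(0,2R/p)$ and are $O(W/p)$. Thus $|I_2|\lesssim p^{-3}W$.

To bound $I_1$, put $h(y)=(1+|y|)^{-2}\delta(y)^{-\alpha}$, so that $|g(z)|\lesssim Nh(pz)$. The function $\Phi$ is $C^2$, with $|D^2\Phi(x)|\lesssim|x|^{s-2}$. The integrand is a second difference of $\Phi$, so its absolute value is at most a constant times
$$(N+|g|)^{s-2}\,|g|\,|\hat f-\xi|\lesssim W\,|z|\,\big(h(pz)+h(pz)^2\big).$$
Hence
$$|I_1|\lesssim Wp^{-3}\int_{|y|<p/4}|y|\,(h+h^2)\,dy\lesssim p^{-2}W.\qquad∎$$

### 5.3 The irregular cells

**Lemma 5.2.** *The children of $u\in\mathcal U$ belong to $\mathcal U$, and*
$$p^{-2}\sum_{j\in J}W(u_j)\le Cp^{-2}E+Cp^{-1}W.$$

*Proof.* Put $d_j=d(j/p)$, so that $d_j\ge1/(\sqrt2\,p)$. The corners of $K$ and the vertices of $p\square$ lie in $\frac{1+i}2+\mathbb Z[i]$. For $z\in\square$, the distance from $j+z$ to this set is $d(z)$. It follows that
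$$\delta(j+z)\ge d(z),\qquad d(T_jz)\ge\tfrac12d_j\,d(z).\tag{8}$$
For the second inequality, use $d(T_jz)\ge d(z)/p$ if $d_j\le2/p$, and $d(T_jz)\ge d_j-1/(\sqrt2\,p)$ otherwise.

In the interior of $\square$,
$$D^2u_j(z)=p^{-1}D^2(u+\chi_1)(T_jz)+D^2\hat w^\pm_\xi(j+z).$$
By (7), $|D^2(u+\chi_1)|\lesssim b\,d^{-1-\alpha}$. Lemma 3.2 and (8) therefore give
$$b(u_j)\lesssim p^{-1}d_j^{-1-\alpha}\,b+|\xi|(1+|j|)^{-3}.\tag{9}$$
The last term is present only if $|j|\le p/4+1$, and then $d_j\gtrsim1$. In particular $u_j\in\mathcal U$.

Next, (5), (7) and $\delta(j)\ge1/\sqrt2$ give $|\xi(u_j)|\lesssim Nd_j^{-\alpha}$. Since $pd_j\gtrsim1$, (9) then yields $N(u_j)\lesssim Nd_j^{-\alpha}$. Multiplying (9) by $N(u_j)^{s-1}$, we obtain
$$W(u_j)\lesssim p^{-1}d_j^{-1-s\alpha}\,W+N^s(1+|j|)^{-3}.$$

On $T_j\square$ we have $d\le2d_j$. As $1+s_0\alpha<2$,
$$p^{-2}\sum_jd_j^{-1-s\alpha}\lesssim\int_\square d^{-1-s_0\alpha}<\infty.$$
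Also $\sum_j(1+|j|)^{-3}\lesssim1$. We conclude using $N^s\lesssim E+W$. ∎

### 5.4 Iteration

Let $C_0\ge1$ serve as the constant in both lemmas. Define
$$L=E+4C_0p^{-2}W,\qquad \lambda_\pm=1\pm\kappa p^{-2}+5C_0^2p^{-4}.$$
Take $p\ge4C_0$ so large that $\frac12\le\lambda_-<1$. The two lemmas give
$$p^{-2}\sum_jL(u_j)\le\lambda_\pm E+\big(C_0+4C_0^2/p\big)p^{-2}W\le\lambda_\pm L(u).\tag{10}$$

**Proposition 5.3.** *For each unit vector $e$ and each $n\ge0$, there are continuous functions $U^\pm_n\in W^{1,2}(F_n)$ equal to $\ell_e$ on $\partial\square$. The function $U_n^+$ is constant on the boundary of each hole of generation at most $n$. For $2\le s\le2+p^{-2}$,*
$$\int_{F_n}\|\nabla U_n^\pm\|^s\lesssim\lambda_\pm^n,\qquad \sum_{c\in\mathcal C_n}\big(\operatorname{osc}_cU_n^\pm\big)^s\lesssim p^2\big(p^{2-s}\lambda_\pm\big)^n.\tag{11}$$

*Proof.* Fix the sign. Start from $u_\emptyset=\ell_e$, and let $u_{\omega j}$ be the $j$th child of $u_\omega$. For $\omega\in J^n$, define $U_n^\pm=p^{-n}u_\omega\circ T_\omega^{-1}$ on $T_\omega\square$.

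Passing from $n$ to $n+1$ does not change the values on boundaries of cells of generation $n$. Continuity and the boundary conditions therefore follow by induction from §5.1.

Since $L(\ell_e)\lesssim1$, iterating (10) gives
$$p^{-2n}\sum_{\omega\in J^n}L(u_\omega)\lesssim\lambda_\pm^n.$$
The first bound in (11) follows from $E\le L$. For the second, Lemma 4.1 gives
$$\big(\operatorname{osc}_{T_\omega\square}U_n^\pm\big)^s\lesssim p^{-ns}N(u_\omega)^s\lesssim p^{2-ns}L(u_\omega).\qquad∎$$

## 6. Resistance of the standard carpets

Let $K=\square$ and let $A$ be the identity. The resistance $\mathcal R_n$ across $F_n$ is defined by
$$\mathcal R_n^{-1}=\inf\int_{F_n}|\nabla v|^2,$$
where $v\in W^{1,2}(F_n)$ equals $-\frac12$ on the left side of $\square$ and $\frac12$ on the right side. Taking $v=U_n^-$ with $e$ horizontal gives $\mathcal R_n^{-1}\lesssim\lambda_-^n$.

Now take $U=U_n^+$ with $e$ vertical. It is constant on the top side, on the bottom side, and on the boundary of each hole. For any $v$ as above, Stokes' formula gives
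$$\int_{F_n}dv\wedge dU=\int_{\partial F_n}v\,dU=1.$$
By the Cauchy–Schwarz inequality, $\mathcal R_n\le\int_{F_n}|\nabla U|^2\lesssim\lambda_+^n$.

Hence $\lambda_-^{-1}\le\rho_p\le\lambda_+$, so $\rho_p=1+\kappa_0p^{-2}+O(p^{-4})$. Finally,
$$2-\dim_{\rm sp}S_p=\frac{2\log\rho_p}{\log((p^2-1)\rho_p)}=\frac{2\log\rho_p}{2\log p+O(p^{-2})}.$$
This proves Theorem 3.

## 7. Pressure and dimension

We return to a general $K$. By (11), the pressure functions of the two constructions satisfy
$$P_\pm(s):=\limsup_{n\to\infty}\frac1n\log\sum_{c\in\mathcal C_n}\big(\operatorname{osc}_cU_n^\pm\big)^s\le\log\lambda_\pm-(s-2)\log p\tag{12}$$
for $2\le s\le2+p^{-2}$. In this section $p$ is fixed while $n\to\infty$.

### 7.1 The upper bound

Choose $m$ with $p^{-m}\le t_0/10$, and let $n\ge m$. For $k=1,2$, let $e_k$ be the $k$th coordinate vector, and take $U^-_{n-m}$ with $e=e_k$. Define $V_k$ on $F_n$ by
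$$V_k=\ell_{e_k}(T_\omega0)+p^{-m}\,U^-_{n-m}\circ T_\omega^{-1}\quad\text{on }F_n\cap T_\omega\square,\qquad\omega\in J^m.$$
On the boundaries of the cells of generation $m$, the function $V_k$ equals the $k$th coordinate. In particular it is continuous.

A curve $\gamma\subset S$ of diameter at least $t_0$ meets these boundaries at two points at distance at least $t_0/2$. So the intervals $V_1(\gamma)$ and $V_2(\gamma)$ have total length at least $t_0/2$. They are covered by the images of the cells meeting $\gamma$. Therefore
$$\sigma(c)=\frac2{t_0}\big(\operatorname{osc}_cV_1+\operatorname{osc}_cV_2\big),\qquad c\in\mathcal C_n,$$
is admissible.

By (11) with $s=2$, we have $\sum\sigma(c)^2\le C'\lambda_-^n$, with $C'$ independent of $n$. There are at most $p^{2n}$ cells. For $1\le q<2$, Hölder's inequality gives
$$M_q(n)\le p^{(2-q)n}\big(C'\lambda_-^n\big)^{q/2}.$$
This tends to $0$ when $(2-q)\log p<\frac q2\log(1/\lambda_-)$. By (3),
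$$2-\operatorname{Cdim}S\ge\frac{\log(1/\lambda_-)}{\log p+\frac12\log(1/\lambda_-)}=\frac{\kappa p^{-2}+O(p^{-4})}{\log p}.\tag{13}$$

### 7.2 The lower bound

Take $U=U_n^+$ with $e$ vertical, and extend it continuously to $\square$ by a constant on each hole. Let $t\in(-\frac12,\frac12)$ differ from these finitely many constants. Call a square of the grid of mesh $p^{-n}$ *black* if $U$ takes the value $t$ on it. Every black square is a cell.

No chain of non-black squares joins the bottom of $\square$ to the top, since $U$ would take the value $t$ on its union. By planar duality, some chain of black cells joins the left side to the right side, with consecutive cells sharing at least a vertex. The boundaries of these cells form a connected polygonal subset of $S$. It contains a curve $\gamma$ of diameter at least $1$.

Let $\sigma$ be admissible, and let $\sigma^*(c)$ be the sum of $\sigma$ over the at most nine cells which meet $c$. Every cell meeting $\gamma$ meets a black cell. Hence
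$$1\le\sum_{c:\ t\in U(c)}\sigma^*(c).$$
Integrate over $t$ and apply Hölder's inequality with $q=s/(s-1)$:
$$1\le\sum_c\sigma^*(c)\operatorname{osc}_cU\le9\Big(\sum_c\sigma(c)^q\Big)^{1/q}\Big(\sum_c(\operatorname{osc}_cU)^s\Big)^{1/s}.$$
Thus $M_q(n)\to\infty$ whenever $P_+(s)<0$.

By (12), $P_+(2+\epsilon)<0$ for
$$\frac{\log\lambda_+}{\log p}<\epsilon\le p^{-2},$$
and this range is non-empty for large $p$. The corresponding exponent is $q=1+(1+\epsilon)^{-1}\ge2-\epsilon$. By (3) and the monotonicity of $M_q(n)$ in $q$, we get $\operatorname{Cdim}S\ge2-\epsilon$. Consequently
$$2-\operatorname{Cdim}S\le\frac{\log\lambda_+}{\log p}=\frac{\kappa p^{-2}+O(p^{-4})}{\log p}.\tag{14}$$
Inequalities (13) and (14) prove Theorem 2, and with it Theorem 1.

### 7.3 Separation of the standard carpets

By Theorem 1,
$$\frac{2-\operatorname{Cdim}S_p}{2-\operatorname{Cdim}S_{p+2}}=\Big(1+\frac2p\Big)^2\,\frac{\log(p+2)}{\log p}\,\big(1+O(p^{-2})\big),$$
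which exceeds $1$ for large $p$. So $\operatorname{Cdim}S_p$ is eventually strictly increasing, with limit $2$. The finitely many earlier values are less than $2$ by (1). This gives $p_0$.

If $X$ embeds quasisymmetrically in $Y$, then every quasisymmetric image of $Y$ contains a quasisymmetric image of $X$. Hence $\operatorname{Cdim}X\le\operatorname{Cdim}Y$, which completes the proof of Corollary 1.1.
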